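\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\bu}{\mathbf{u}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fix}{fix}

\begin{document}
\title{Finite Simple Groups and the Ramanujan Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

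\begin{abstract}
We show that for every $\ve>0$ and every $k\geq k_0(\ve)$, all but finitely many non-abelian finite simple groups have a $k$-regular Cayley graph whose non-trivial eigenvalues are at most $(2+\ve)\sqrt k$ in absolute value. The constant $2$ is best possible.
\end{abstract}

\section*{Introduction}

For a finite $k$-regular graph $Y$, let $\lambda(Y)$ be the norm of its adjacency matrix on the functions of sum zero. The smaller $\lambda(Y)$ is, the better $Y$ expands. By the Alon--Boppana theorem~\cite{Ni}, $\lambda(Y)\geq 2\sqrt{k-1}-o(1)$ as $|Y|\to\infty$, and $2\sqrt{k-1}$ is called the Ramanujan bound.

Kassabov, Lubotzky and Nikolov~\cite{KLN} proved that the non-abelian finite simple groups other than the Suzuki groups are expanders uniformly. The Suzuki groups were added by Breuillard, Green and Tao~\cite{BGT}. Breuillard and Lubotzky~\cite{BL} then asked whether these Cayley graphs can be chosen close to the Ramanujan bound.

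The bound is attained for certain groups $\PSL_2(q)$~\cite{LPS,Ma,Mo}. For all simple groups together, the best result so far is $\lambda\leq k^{1/2+o(1)}$, due to Jeronimo, Mittal, Roy and Wigderson~\cite{JMRW}, who left open the removal of the $o(1)$ from the exponent. The bound $(2+o(1))\sqrt k$ was known for the unbounded degrees $k\gg\log^4|G|$~\cite{BvH}. In bounded degree it was known for Schreier graphs of $\Sym(n)$ on points~\cite{Fr} and on tuples whose length is a small power of $n$~\cite{Ca}.

\medskip

We remove the $o(1)$ from the exponent and obtain the right constant:

\begin{theorem}\label{main}
For every $\ve>0$ there is $k_0$ such that the following holds for each $k\geq k_0$. All but finitely many non-abelian finite simple groups $G$ have a symmetric generating set $S$ of size $k$ with
$$\lambda(\Cay(G;S))\leq(2+\ve)\sqrt k .$$
\end{theorem}

Here $k_0$ depends neither on the rank nor on the field. One expects more, namely $\lambda\leq 2\sqrt{k-1}+o(1)$ as $|G|\to\infty$ for each fixed $k\geq3$. We do not prove this. Our generators are random, but in large rank their distribution is not uniform.

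\medskip

The proof has two halves. The first is a density estimate in the sense of Sarnak and Xue~\cite{SX}: in an irreducible representation of dimension $D$, at most $D^{1-\gamma}$ eigenvalues are too large, where $\gamma>0$ does not depend on $G$. In bounded rank this follows from the girth bound of~\cite{GHSSV}. In unbounded rank no adequate girth bound is known. There we prescribe the generators on a small part of the natural module, or of $\{1,\dots,n\}$, according to a fixed labelled graph $X$.

The graph $X$ comes from percolation with parameter about $1/\sqrt k$. If a subgraph of a Schreier graph violates the Ramanujan bound, then its reduced paths multiply at a rate greater than $\sqrt k$, so many of them survive in $X$. The expanders of~\cite{KLN}, written on the edges of $X$, then force the subgraph to be large. On the other hand, the degree of $X$ is about $\sqrt k$, which is just small enough not to create a large eigenvalue.

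In the second half we add the generators one at a time, moving a barrier in the manner of~\cite{BSS}. A new generator carries the span of the offending eigenvectors almost entirely off itself. This reduces their number, and iteration brings it down to zero.

\medskip

Section~\ref{sec:rep} contains this second half, and \S\ref{sec:small} applies it to groups of small rank. The graph $X$ is built in \S\ref{sec:X}. The classical groups of large rank are treated in \S\ref{sec:cl}, and $\Alt(n)$ and $\Sym(n)$ in \S\ref{sec:alt}. By the classification, these cases cover all but finitely many simple groups.

\medskip

\noindent\textbf{Conventions.}
Fix $0<\ve<1/100$. We prove the bound $(2+9\ve)\sqrt k$ for even $k=2d$. For odd $k$ one adjoins an involution, which changes $\lambda$ by at most $1$. Throughout, $k$ is large in terms of $\ve$, and $|G|$ is large in terms of $k$. Positive constants $c,C$ depend at most on $\ve$, while $C_k$ may also depend on $k$. ``With high probability'' (whp) refers to $|G|\to\infty$ with $k$ fixed. We put
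$$
\Lambda=2\lceil\log k\rceil,\quad R=\Lambda^{11},\quad \eta=k^{-1/100},\quad J=k^{1/20},\quad \theta=(1+2\ve)\sqrt k,
$$
$$
z_t(a)=\theta+2t/\theta+a\sqrt k,\qquad z_t=z_t(0)\qquad(0\leq t\leq d).
$$
The notation $\ell\approx x$ means that $\ell$ is the largest even integer not exceeding $x$.

\section{Large eigenvalues in a representation}\label{sec:rep}

Let $F$ be free on $s_1,\dots,s_d$, let $F_t=\la s_1,\dots,s_t\ra$, and let $A_t=\sum_{i\leq t}(s_i+s_i^{-1})$. Write $A_t^\ell(w)$ for the coefficient of $w$ in $A_t^\ell$. The function $f(w)=\theta^{-|w|}$ on $F_t$ satisfies $A_tf\leq z_tf-\theta 1_{\{1\}}$. Together with Kesten's bound $A_t^\ell(1)\leq(2\sqrt{2t})^\ell$, this gives
\begin{equation}\label{tree}
A_t^\ell(w)\leq \frac{z_t^\ell}{\theta^{|w|}},\qquad
\sum_{\ell\geq0}\frac{A_t^\ell(1)}{z_t^{\ell+1}}\leq\frac1\theta,\qquad
A_t^\ell(1)\leq\frac{z_t^\ell}{(1+\ve^2)^{\ell}}.
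\end{equation}

For $t\geq 1$, the sum of the reduced words of length $j$ in $F_t$ is a polynomial $p_j(A_t)$. We use the following standard facts. For even $j$, the polynomial $p_j$ is even, increasing on $[2\sqrt{2t-1},\infty)$, and at least $-2(j+1)k^{j/2}$ on $\mathbb R$. If $x=\vt+(2t-1)/\vt$ with $\vt\geq\theta$, then for all $j$
\begin{equation}\label{sphere}
\tfrac12\vt^j\leq p_j(x)\leq C\vt^j,\qquad
\sum_{i}\frac{p_i(A_t)}{\vt^{i}}=(\vt-\vt^{-1})\sum_i \frac{A_t^i}{x^{i+1}},
\end{equation}
where the identity holds coefficient by coefficient.

Given $g_1,\dots,g_d\in G$, we evaluate words by $s_i\mapsto g_i$. For a unitary representation $V$ of $G$ of dimension $D$, let $P_t(a)$ be the spectral projection of $A_t$ for the eigenvalues of absolute value greater than $z_t(a)$. Put
$$N_V(a)=\max_{t\leq d}\rk P_t(a).$$
Since $z_d(8\ve)\leq(2+9\ve)\sqrt k$, our aim is $N_V(8\ve)=0$ for all non-trivial irreducible $V$. For even $\ell$ and $0\leq a,b\leq1$ we have
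\begin{equation}\label{moment}
P_t(a)\leq z_t(a)^{-\ell}A_t^\ell,\qquad z_t(a+b)\geq(1+b/4)z_t(a).
\end{equation}

\subsection*{Adding one generator}

For $s=s_{t+1}$, let $\cW_t$ consist of the words
$$s,\qquad sus,\qquad s^{-1}us\ \ (u\neq1),\qquad sus^{-1}\ \ (u\neq1),$$
where $u\in F_t$ and $|u|\leq\Lambda^2$. Put $P=P_t(a)$. Call $t$ \emph{$(a,\nu)$-regular} if there is a contraction $T=TP$ such that
\begin{itemize}
\item $P-T$ has at most $\nu$ singular values greater than $k^{-2}$;
\item each $T^*WT$, $W\in\cW_t$, has at most $\nu$ singular values greater than $e^{-\Lambda^3}$.
\end{itemize}

\begin{lemma}\label{step}
If all but at most $k^{1/3}$ of the indices $0\leq t<d$ are $(a,\nu)$-regular, then $N_V(a+20k^{-1/6})\leq C_k\nu$.
\end{lemma}

\begin{proof}
Let $\Delta=k^{1/3}$, and let $n_+$ count positive eigenvalues. For regular $t$ put $A=A_t$, $Y=g_{t+1}+g_{t+1}^{-1}$ and $y_0=z_t(a)+\Delta$. We claim that for $y\geq y_0$ and $y'=y+2/\theta+20/\Delta^2$,
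\begin{equation}\label{onestep}
n_+(A+Y-y')\leq n_+(A-y)+C_k\nu .
\end{equation}

Let $Q=1-P$. On the range of $Q$, the compression of $y'-A-Y$ is at least $\Delta-2$, and its inverse is within $3/\Delta^2$ of $Q(y'-A)^{-1}$. By Schur complementation, the left side of \eqref{onestep} is at most
$$n_+\bigl(P(A-y'+B+12/\Delta^2)P\bigr),\qquad B=Y+YQ(y'-A)^{-1}Y.$$
Since $\|B\|\leq3$, we may replace $PBP$ by $T^*BT$ at a cost of $6k^{-2}$ in norm and $2\nu$ in rank.

With $m=\Lambda^2$, the polynomial
$$r(x)=\sum_{j<m}\frac{x^j}{y_0^{j+1}}+\frac{x^m}{\Delta y_0^m}$$
is at least $1/(y_0-x)$ for $x\leq z_t(a)$, and is positive everywhere. Hence $B\leq Y+Yr(A)Y$. By \eqref{tree}, the coefficient of the empty word in $r(A)$ is at most $1/\theta+1/k$. The sum of all its coefficients is at most $k^{m/2}\leq e^{\Lambda^3/4}$. Every non-trivial word in $Y+Yr(A)Y$ lies in $\cW_t\cup\cW_t^{-1}$. So $T^*BT\leq2/\theta+3/k$ up to an operator of rank at most $C_k\nu$. This proves \eqref{onestep}.

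For irregular $t$ we use $n_+(A+Y-y-2)\leq n_+(A-y)$. Start with $A_0=0$ and $y=z_0(a)+\Delta$. At time $t$ the barrier $y$ lies between $z_t(a)+\Delta$ and $z_t(a)+13\Delta$. Negative eigenvalues are treated by replacing each $g_i$ by $-g_i$.
\end{proof}

\subsection*{Random generators}

Let $H\leq G$. For an operator or a group element $v$, put
$$\cE(v)=\E_{h\in H}\,h^{-1}vh,\qquad \cS(v)=\E_{h\in H}\,hvh.$$
An element of the group algebra \emph{decays} if, in every unitary representation of $G$ and for every $M\geq1$, it has norm at most $C_kM^{-\eta}$ on the sum of the $H$-isotypic components whose irreducible degree exceeds $M$.

For a finite group $K$ let $\zeta(K)=\sum_\chi\chi(1)^{-2}$, summed over the irreducible characters. Liebeck and Shalev~\cite{LS1,LS2} proved that
\begin{equation}\label{zeta}
\sum_{\chi(1)>1}\chi(1)^{-s}\to0\qquad(|K|\to\infty)
\end{equation}
for symmetric groups if $s>0$, and for quasisimple groups if $s>1$. In particular $\zeta$ is bounded on these groups.

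Independent random elements $g_1,\dots,g_d$ are \emph{admissible} if:
\begin{enumerate}
\item[(A1)] the law of each $g_i$ is left and right $H$-invariant, and $\zeta(H)\leq C_k$;
\item[(A2)] whp, $\cE(v)$ decays for all $G$-conjugates $v$ of all non-trivial words of length at most $\Lambda^2$;
\item[(A3)] $\cS(ug_{t+1})$ always decays, for all $t<d$ and $u\in F_t$ with $|u|\leq\Lambda^2$.
\end{enumerate}
By (A2), the $k$ elements $g_i^{\pm1}$ are whp distinct modulo the centre in all the cases below.

A projection $P$ on $V$ is \emph{$\delta$-spread} if there is a projection $\Pi$ commuting with $H$ such that $\|(1-\Pi)\cE(P)\|\leq\delta$, and $\Pi P$ has at most $\delta\rk P$ singular values greater than $k^{-2}$. If $H=G$ and $V$ is irreducible, then by Schur's lemma every projection of rank at most $\delta D$ is $\delta$-spread, with $\Pi=0$.

\begin{proposition}\label{machine}
Let $g_1,\dots,g_d$ be admissible, and fix $V$, $a$ and $0<\delta<1$. Outside an event of probability $C_k\delta^J$, the following is true. If the event in {\rm(A2)} holds and all $P_t(b)$ with $b\geq a$ are $\delta$-spread, then
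$$N_V(a+k^{-1/10})\leq C_k\delta^JD.$$
\end{proposition}

\begin{proof}
Fix $b$ and $g_1,\dots,g_t$. Assume that $P=P_t(b)$ is $\delta$-spread and that the words in $F_t$ satisfy the condition in (A2). Put $\rho=\rk P$, $T=(1-\Pi)P$ and $P'=TT^*$. Then $0\leq P'\leq1$, $\tr P'\leq\rho$ and $\cE(P')\leq\delta$. We claim that, averaging over $g=g_{t+1}$,
\begin{equation}\label{HS}
\E\|T^*WT\|_2^2=\E\tr(P'WP'W^{-1})\leq C_k\delta^{\eta/8}\rho\qquad(W\in\cW_t),
\end{equation}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

Condition on the coset $gH$ and write $g=g'h$. For $W=g$ the expectation is at most $\delta\rho$. Next,
$$g^{-1}ug=h^{-1}(g'^{-1}ug')h,\qquad gug=g'\cdot h(ug')h,$$
and $gug^{-1}$ is treated like $g^{-1}ug$ by conditioning on $Hg$. In these cases the expectation is at most $\sqrt\rho\,\|\Phi P'\|_2$, where $\Phi$ is a decaying contraction in the conjugation representation on $\mathrm{End}(V)$. The component of $P'$ of $H$-type $\tau$ has squared norm
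$$\tau(1)\,\E_h\overline{\tau(h)}\tr(P'hP'h^{-1})\leq\tau(1)^2\delta\rho,$$
because the traces are non-negative. Also $\sum_{\tau(1)\leq M}\tau(1)^2\leq M^4\zeta(H)$. Hence
$\|\Phi P'\|_2\leq C_k(M^2\delta^{1/2}+M^{-\eta})\sqrt\rho$, and $M=\delta^{-1/8}$ gives \eqref{HS}.

Say that $t$ \emph{fails} if the two assumptions hold but $\|T^*WT\|_2^2>\delta^{\eta/16}\rho$ for some $W\in\cW_t$. This event depends only on $g_1,\dots,g_{t+1}$. Given $g_1,\dots,g_t$, it has probability at most $C_k\delta^{\eta/16}$. So the probability that more than $k^{1/3}$ indices fail is at most $C_k\delta^J$. Otherwise, under the hypotheses of the proposition, Lemma~\ref{step} gives
$$N_V(b+20k^{-1/6})\leq C_k\delta^{\eta/16}N_V(b).$$
Apply this $\lceil16J/\eta\rceil$ times, starting from $b=a$. The total increase of $b$ is less than $k^{-1/10}$.
\end{proof}

The next lemma is used to verify (A2) and (A3). We write $\|\cdot\|_\tau$ for the norm on the $\tau$-isotypic component of a representation of $G$, where $\tau$ is an irreducible character of $H$.

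\begin{lemma}\label{swap}
{\rm(i)} Let $K=K_1\times K_2\times K_3\leq H$, where each $K_i$ commutes with $v^{-1}K_iv$. Then
$$\|\cE(v)\|_\tau^{12}\leq\zeta(K)\,\E_{x\in K}|\tau(x)/\tau(1)|^2.$$
{\rm(ii)} $\cS(v)$ maps the $\tau$-component to the $\bar\tau$-component, and
$$\|\cS(v^{-1})\|_{\bar\tau}^2=\|\cS(v)\|_\tau^2\leq\E_{h\in H}\|\cE(v^{-1}hv)\|_\tau.$$
\end{lemma}

\begin{proof}
(i) The operator $\Psi_i=\E_{x\in K_i}x^{-1}vx$ commutes with $K_i$, and
$$\Psi_i^*\Psi_i=\E_{x,y\in K_i}(v^{-1}xy^{-1}v)\,x^{-1}y.$$
Average this under conjugation by $K_i$. On the component of $K_i$-type $\chi_i$ we obtain $\E_x(v^{-1}xv)\overline{\chi_i(x)}/\chi_i(1)$, which is a projection divided by $\chi_i(1)^2$. The operator $\Psi=\E_{x\in K}x^{-1}vx$ is an average of $K$-conjugates of each $\Psi_i$. So it has norm at most $\chi(1)^{-1/3}$ on the component of $K$-type $\chi$.

Write $\tau|_K=\sum m_\chi\chi$. For a unit vector $\xi$ of type $\tau$, Schur's lemma and Jensen's inequality give
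$$\|\cE(v)\xi\|^2\leq\E_h\|\Psi h\xi\|^2\leq\sum_\chi\frac{m_\chi\chi(1)}{\tau(1)}\chi(1)^{-2/3}
\leq\Bigl(\sum_\chi\frac{m_\chi}{\tau(1)\chi(1)}\Bigr)^{1/3}.$$
Now apply Cauchy--Schwarz.

(ii) The first assertion is Schur orthogonality, and $\cS(v)^*=\cS(v^{-1})$. We have $v\cS(v)=\E_{x\in vH}x^2$. Therefore
$$\cS(v)^*\cS(v)=\E_{x,h}(xh^{-1})^{-2}x^2=\E_{x,h}\,hx^{-1}hx=\E_h\,h\,\cE(v^{-1}hv).\qedhere$$
\end{proof}

\section{Groups of Lie type of small rank}\label{sec:small}

Let $G$ be simple of Lie type, of absolute rank $r\leq k^{1/300}$. Take $H=G$ and uniformly random $g_i$. We use two results.
\begin{enumerate}
\item For a quasisimple group $G$ of Lie type, every irreducible character satisfies $|\chi(x)|\leq\chi(1)^{1-c\log|x^G|/\log|G|}$ (Larsen and Tiep~\cite{LT}).
\item For a fixed type, whp no non-trivial word of length less than
$$(1-o(1))\log|G|/(\dim\mathbf G\cdot\log k)$$
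vanishes on the $g_i$, where $\mathbf G$ is the ambient algebraic group (\cite{GHSSV}; for twisted types see also~\cite{BGGT}).
\end{enumerate}

By the minimal degree bounds of~\cite{LaSe}, non-trivial classes have size at least $|G|^{c/r}$. So $|\chi(x)|/\chi(1)\leq\chi(1)^{-c/r}$ for $x\neq1$, and (A2) follows. Lemma~\ref{swap}(ii) gives (A3), since $\E_h|\chi(h)|\leq1$.

Let $V$ be non-trivial and irreducible, and take $\ell\approx c\log D/(r^2\Lambda)$ with $c$ small. Then
$$D^{-1}\tr A_t^\ell\leq A_t^\ell(1)+k^\ell D^{-c/r}\leq A_t^\ell(1)+1.$$
By \eqref{tree} and \eqref{moment}, $N_V(0)\leq D^{1-\eta}$. Proposition~\ref{machine} with $\delta=D^{-\eta}$ gives $N_V(\ve)=0$, outside an event of probability $C_kD^{-\eta J}$. By \eqref{zeta}, whp this holds for all $V$ at once.

\section{A test graph via percolation}\label{sec:X}

In this section $\Gamma$ is $\Alt(m)$, $m\geq5$, or $\SL_m(q)$, $m\geq3$. By~\cite{K1,K2,KLN}, these groups have generators $\gamma_1,\dots,\gamma_{k_1}$ with $k_1$ absolute and with a uniform spectral gap. We regard $\mathcal A=\{1,\gamma_1^{\pm1},\dots,\gamma_{k_1}^{\pm1}\}$ as an alphabet common to all $\Gamma$.

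A \emph{labelled graph} is a finite set $X$ on which each letter $s=s_i^{\pm1}$ acts by a partial bijection, inverse letters acting by inverse maps. Each edge carries a label $\gamma(s,x)\in\mathcal A$, with $\gamma(s^{-1},sx)=\gamma(s,x)^{-1}$. For a subset $Y$ of an $F$-set, $\|A_t\|_Y$ is the norm of the compression of $A_t$ to $\ell^2(Y)$.

\begin{proposition}\label{test}
There is a labelled graph $X$ with $\log|X|\leq\Lambda^{10}$, degrees at most $\theta$ and girth greater than $\Lambda^4$, which has the following property. Let $Y$ be a finite subset of an $F$-set. Let $\psi$ be a map from $Y\times X$ to a $\Gamma$-set such that
$$\psi(sy,sx)=\gamma(s,x)\psi(y,x)$$
whenever $y,sy\in Y$ and $sx$ is defined. If the orbit of every value of $\psi$ has size at least $2|X||Y|$, then $\|A_t\|_Y\leq z_t$ for all $t$.
\end{proposition}

The threshold is that of percolation on trees~\cite{Ly}. The fractional moment below is estimated by conditioning on one path, as in~\cite{LPP}, and by Davies' method of exponential weights.

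\begin{proof}
\emph{Construction.}
Put $\ell=\Lambda^4$ and $\alpha=\Lambda^{-3}$. Choose a dyadic rational $p\in[k^{-1/2},(1+\ve)k^{-1/2}]$ with denominator at most $k$. Let $\mu$ be the probability measure on $\mathcal A$ that gives each letter other than $1$ a fixed dyadic mass. We take this mass, depending only on $\ve$, so small that $(\sum_u\mu(u)^{1/2})^2\leq1+\ve$. By Jensen's inequality,
$$\sum_u\mu(u)^{1-\alpha}\leq(1+\ve)^\alpha.$$

Embedding $F$ in $\SL_2(\mathbb Z)$ and reducing modulo a prime, we get a quotient $\bar F$ of order at most $k^{C\ell}$ whose Cayley graph has girth greater than $2\ell+4$. Keep each edge of this graph with probability $p$, and give it a label of law $\mu$. We need these choices to be only $(2\ell+2)$-wise independent. Polynomials of degree less than $2\ell+2$, over a field of characteristic $2$ and size between $k|\bar F|$ and $2k|\bar F|$, provide a uniform sample space of size at most $e^{C\Lambda^9}$.

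Let $X'$ be the disjoint union of the resulting graphs over the sample space. To obtain $X$, delete all edges at the vertices of degree greater than $\theta$.

\emph{Counting paths in $Y$.}
Suppose that $\|A_t\|_Y>z_t$. We may take $Y$ to be connected. Attach trees at the missing edges, so as to get a Schreier graph of $F_t$. Its essential spectrum lies in $[-2\sqrt{2t-1},2\sqrt{2t-1}]$. Hence its norm
$$\lambda=\vt+(2t-1)/\vt,\qquad\vt>\theta,$$
is an eigenvalue with a positive unit eigenfunction $\vp$. Along the trees $\vp$ decreases by the factor $\vt$ at each step, so $\|\vp1_Y\|^2\geq1-k/\theta^2\geq\ve$.

Give a reduced path $\pi=(\pi_0,\dots,\pi_\ell)$ in $Y$ the weight $\vp(\pi_0)\vp(\pi_\ell)$. A reduced path with both ends in $Y$ stays in $Y$. So the total weight is
$$\la p_\ell(A_t)\vp1_Y,\vp1_Y\ra\geq\ve^2p_\ell(\lambda)-2(\ell+1)k^{\ell/2}\geq c\vt^\ell.$$

For $\bu\in\mathcal A^\ell$, let $N(y,x,\bu)$ be the weight of the paths from $y$ whose word can be read in $X$ from $x$ with the labels $\bu$. Put $M(y,x,\bu)=\vp(y)^2\prod_i\mu(u_i)$. Let $\int$ denote summation over $y,\bu$ and averaging over $x$. Given that a word can be read in $X'$, Chebyshev's inequality shows that each vertex on the way has degree greater than $\theta$ with probability at most $C/\sqrt k$. Thus
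\begin{equation}\label{first}
\int N\geq c(p\vt)^\ell.
\end{equation}

\emph{Using the expansion of $\Gamma$.}
The image $Z$ of $\psi$ contains at most half of any orbit, so the compression of $\mu$ to $\ell^2(Z)$ has spectrum below $1-c$. Applying its resolvent to $1_Z$, we get a function $f$, positive on $Z$ and zero elsewhere, with $\sum_u\mu(u)f(uz)\leq(1-c)f(z)$ for $z\in Z$. Put
$$r(y,x,\bu)=f(u_\ell\cdots u_1\psi(y,x))/f(\psi(y,x))$$
if all the points $u_i\cdots u_1\psi(y,x)$ lie in $Z$, and $r=0$ otherwise. Then $\int Mr\leq(1-c)^\ell$.

Reversing a path in $Y\times X$ preserves its weight and inverts $r$. Hence $\int N\leq\int Nr^{\alpha/(1+\alpha)}$, and H\"older's inequality gives
\begin{equation}\label{holder}
\Bigl(\int N\Bigr)^{1+\alpha}\leq(1-c)^{\alpha\ell}\int N(N/M)^\alpha.
\end{equation}

\emph{The fractional moment.}
To bound the last integral we may replace $X$ by $X'$. Condition on a path $\pi$ being read with the labels $\bu$. A path which shares exactly $j$ initial steps with $\pi$ is then read with the same labels with probability $p^{\ell-j}\prod_{i>j}\mu(u_i)$. By \eqref{sphere}, these paths have total weight at most $C\vp(\pi_0)\vt^{\ell-j}\vp(\pi_j)$. So the conditional expectation of $(N/M)^\alpha$ is at most
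$$C\sum_{j=0}^\ell\Bigl(\frac{(p\vt)^{\ell-j}\vp(\pi_j)}{\vp(\pi_0)\mu(u_1)\cdots\mu(u_j)}\Bigr)^\alpha.$$
Sum over $\bu$ and $\pi$, using \eqref{sphere} for the last $\ell-j$ steps. Since $p\vt\geq1+2\ve$, we get
\begin{equation}\label{frac}
\int N(N/M)^\alpha\leq C(p\vt)^{(1+\alpha)\ell}\sum_{j\geq0}\vt_1^{-j}\la p_j(A')\vp,\vp\ra,
\end{equation}
where $\vt_1=\vt\bigl(\frac{1+2\ve}{1+\ve}\bigr)^\alpha$ and $A'=\vp^{-\alpha}A_t\vp^\alpha$.

The values of $\vp$ at adjacent vertices differ by a factor of at most $k$. Comparing the symmetric part of $A'$ with $A_t$ entry by entry, we see that $A'$ has numerical radius at most $\lambda'=\lambda\cosh(\alpha\Lambda)$. The power inequality for the numerical radius gives $\la A'^i\vp,\vp\ra\leq\lambda'^i$.

Put $\lambda_1=\vt_1+(2t-1)/\vt_1$. Then $\lambda_1-\lambda\geq c\alpha\vt$, whereas $\lambda'-\lambda\leq2\alpha\vt/\Lambda$. By \eqref{sphere}, the sum in \eqref{frac} is at most $\vt_1/(\lambda_1-\lambda')\leq C/\alpha$. Now \eqref{first}--\eqref{frac} give $1\leq C\Lambda^3(1-c)^\Lambda$, which is false for large $k$.
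\end{proof}

We fix this graph $X$. Call $w\in F$ \emph{open} if its reduced form can be read along some path in $X$. There are at most $|X|\theta^j$ open words of length $j$. By \eqref{tree} and \eqref{moment},
\begin{equation}\label{open}
\sum_{w\text{ open}}A_t^R(w)\leq(R+1)|X|z_t^R\leq k^{-5}z_t(\ve)^R.
\end{equation}

\section{The classical groups}\label{sec:cl}

Let $G$ be one of the quasisimple groups $\SL_n(q)$, $\mathrm{SU}_n(\sqrt q)$, $\mathrm{Sp}_n(q)$, $\Omega^{(\pm)}_n(q)$, with $n\geq k^{1/300}$. Let $E=\F_q^n$ be its natural module, with its non-degenerate form $(\,,)$. In the linear case we use the following convention. A vector is an element of $E$ or of $E^*$. A subspace is a pair of subspaces, one in each, and its dimension is the sum of their dimensions. The form is the evaluation pairing.

Let $\supp(x)$ be the least codimension of an eigenspace of $x$ on $E\otimes\overline\F_q$. The theorem of Larsen and Tiep~\cite{LT} takes the form
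\begin{equation}\label{LT}
|\chi(x)|/\chi(1)\leq\chi(1)^{-c\supp(x)/n}.
\end{equation}
There are at most $q^{2n}$ irreducible characters~\cite{FG}, and the non-trivial ones have degree at least $q^{cn}$~\cite{LaSe}.

We also need three standard facts about subspaces of dimension $i\leq n/10$.
\begin{enumerate}
\item[(G1)] Every isometry between two of them extends to an element of $G$ (Witt's lemma).
\item[(G2)] The pointwise stabilizer of such a subspace moves any vector outside it through an orbit of size at least $q^{n-i-2}$ (see~\cite[\S2]{LT}).
\item[(G3)] An $i$-dimensional space with a possibly degenerate form of the given kind has between $cq^{ni}/f$ and $Cq^{ni}/f$ isometric embeddings, where $f$ is the number of forms of this kind on the space.
\end{enumerate}
For (G3), choose the images of a basis in turn. Gauss sums give the expected number of choices at each step, with relative error $O(q^{2i+2-n/2})$.

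\subsection*{The generators}

Put $n_0=e^{\Lambda^{11}}$. If $n<n_0$, let $E_1=0$ and take the $g_i$ uniform in $G$.

If $n\geq n_0$, let $m=2\lfloor n/(4k|X|)\rfloor$. Choose pairwise orthogonal hyperbolic subspaces $B_x=U_x\oplus U_x^*$, $x\in X$, with each $U_x$ identified with $\F_q^m$. Let $E_1$ be their sum, so that $\dim E_1\leq n/k$. Take $\Gamma=\SL_m(q)$. Let $g_i$ be uniform among the elements of $G$ which map $B_x$ to $B_{s_ix}$ by $\gamma(s_i,x)$ whenever $s_ix$ is defined. Such elements exist in $\SL(\bigoplus U_x)\leq G$.

In both cases $H$ is the pointwise stabilizer of $E_1$. It is the quasisimple classical group of $E_1^\perp$, and (A1) holds.

We follow the trajectory of a vector under a word, revealing the generators only as they are needed, as in~\cite{BS,EJ}. At each moment a letter is known on the span of its prescribed blocks and of some vectors already met. The application of a letter is \emph{free} if the current vector lies outside this span. During the first $n/200$ steps, (G2) shows that the result of a free step is uniform on a set of size at least $q^{0.99n}$. Call a vector \emph{new} if it is outside the span of $E_1$ and all earlier vectors. In a reduced word, the step from a new vector is free.

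Call $v\in G$ \emph{generic} if $\dim\ker f(v)\leq n/2$ on $E$ for all non-zero $f\in\F_q[T]$ of degree at most $3$. A generic element has support at least $n/2$. Put
$$\ell_0=\max\bigl(\Lambda^5,\,2\lfloor\log q/(20\Lambda)\rfloor\bigr).$$

\begin{lemma}\label{words}
{\rm(i)} A non-trivial word $w$ of length at most $n/1000$ is generic with probability at least $1-q^{-n/4}$. If it is not open, then $wE_1\cap E_1=0$ with probability at least $1-q^{-n/4}$.

{\rm(ii)} A uniform $h\in H$ is generic with probability at least $1-q^{-cn^2}$.

{\rm(iii)} Whp all non-trivial words of length at most $2\ell_0$ have support at least $n/20$.

{\rm(iv)} Fix $g_1,\dots,g_t$. Let $w\in F_{t+1}$ be reduced, with between $1$ and $n/1000$ letters $s_{t+1}^{\pm1}$. Suppose that its maximal non-empty subwords from $F_t$ have support at least $n/20$. Then $\E|\chi(w)|\leq q^{-cn}\chi(1)$ for every irreducible $\chi\neq1$.
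\end{lemma}

\begin{proof}
(i) For genericity we may take $w$ to be cyclically reduced. Follow $y\notin E_1$ through $w^3$. With probability at least $1-q^{-0.9n}$ all the vectors are new. So the expected number of $y\in E$ for which $y,wy,w^2y,w^3y$ are dependent is at most $2q^{n/10}$, and Markov's inequality applies.

If $w$ is not open, the trajectory of any non-zero $y\in E_1$ reaches a free step. With probability at least $1-q^{-0.9n}$, all the vectors from then on are new. Sum over $y$.

(ii) Fix $f$, and follow $j=\lfloor n/1000\rfloor$ independent uniform vectors through $h^3$, one after another. As in (i), $\E(|\ker f(h)|/q^n)^j\leq q^{-0.9nj}$. Apply Markov's inequality and sum over $f$.

(iii) There are at most $C_kq^{1/10}$ such words. If $\log q\leq n$, use (i).

Suppose that $\log q>n$. Let $q_0=\sqrt q$ in the unitary case and $q_0=q$ otherwise. By the girth bound quoted in \S\ref{sec:small}, there is a tuple in $\SL_2(q_0)$ on which none of our words is scalar. Let $\SL_2(q_0)$ act diagonally on a hyperbolic subspace $U\oplus U^*$ of $E_1^\perp$ with $\dim U=2\lfloor n/5\rfloor$. Combining the tuple with the prescribed action on $E_1$, we get a possible value $(g_i^\circ)$ of $(g_i)$. For each of our words $w$ there is $y\in\SL_2(q_0)$ such that some minor of $wy-yw$ of size $\lfloor n/5\rfloor$ is non-zero at $(g_i^\circ)$. Wherever this minor is non-zero, $\supp(w)\geq n/20$.

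Now $g_i=g_i^\circ h_i$, where $h_i$ is uniform in the classical group fixing the prescribed blocks of $s_i$ pointwise. Let $x(T)$, $T\in\F_{q_0}$, be the upper unitriangular matrices of our $\SL_2(q_0)$. Replace each $h_i$ by a product of $C$ independent random conjugates of elements $x(T)$, with independent uniform parameters $T$. By \eqref{LT} and \eqref{zeta}, this changes the law by $o(1)$ in total variation. Fix the conjugating elements. The minor is then a polynomial of degree at most $C\log^2q$ in the parameters, and it is non-zero at the origin. By the Schwartz--Zippel lemma it vanishes with probability at most $C\log^2q/q_0$. Sum over $w$.

(iv) Follow a uniform $y\in E$, treating each maximal subword $u\in F_t$ as a single move. Let $v$ be $y$ or the result of a free step, and let $Z$ be the span of $E_1$ and the earlier vectors. If the next move is $u$, then the number of $v$ with $v\in Z$ or $uv\in Z+\la v\ra$ is at most $|Z|+q|Z|q^{0.95n}\leq q^{0.96n}$. So with probability at least $1-q^{-cn}$ all the vectors are new, and $wy\notin\la y\ra$.

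An eigenspace of dimension greater than $n/2$ is defined over $\F_q$. Hence Markov's inequality gives $\supp(w)\geq cn$ outside an event of probability $q^{-cn}$. Apply \eqref{LT}.
\end{proof}

\begin{lemma}\label{cladm}
If $v$ is generic, then $\|\cE(v)\|_\tau\leq C\tau(1)^{-c}$. The $g_i$ are admissible.
\end{lemma}

\begin{proof}
We construct $j=\lfloor n/200\rfloor$ mutually orthogonal hyperbolic pairs in $E_1^\perp$ whose span $Y$ satisfies $vY\perp Y$. Suppose that part of $Y$ has been built. Put $Z=E_1+Y+vY+v^{-1}Y$, so that $\dim Z\leq n/25$.

Consider the singular vectors $e\in E$ with $e,ve\perp Z$ and $(e,ve)=(e,v^2e)=0$. By Warning's second theorem there are at least $q^{n-2\dim Z-10}$ of them. Since $v$ is generic, at most $q^{4+\dim Z+n/2}$ vectors $e$ make $v^{-1}e,e,ve,v^2e$ dependent modulo $Z$. So we can choose $e$ with these four vectors independent modulo $Z$.

Choose $f_0$ orthogonal to $Z,v^{-1}e,ve,v^2e$, with $(e,f_0)=1$. Put $f=f_0+\alpha e+\beta ve$. Then $(e,f)=1$, $(ve,f)=(e,vf)=0$ and $(f,vf)=(f_0,vf_0)+\beta$. Choose $\beta$ so that $(f,vf)=0$, and $\alpha$ so that $f$ is singular. In the linear case simply take $f=f_0$. The pair $e,f$ extends $Y$.

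Let $K=\SL_j(q)\leq H$ act naturally on $Y$ and trivially on $Y^\perp$. It commutes with $v^{-1}Kv$. Counting matrices of small rank shows that all but a proportion $q^{-cn^2}$ of $K$ has support at least $j/4$. Lemma~\ref{swap}(i), and \eqref{LT} for $H$, give the bound on $\cE(v)$. Now (A2) follows from Lemma~\ref{words}(i), and (A3) from Lemmas~\ref{swap}(ii) and~\ref{words}(ii).
\end{proof}

\subsection*{The density estimate}

\begin{proposition}\label{cldens}
Let $\gamma=e^{-\Lambda^{12}}$. Whp every non-trivial irreducible $V$ satisfies
$$N_V(\ve)\leq D\min\bigl(q^{-n/\Lambda^2},D^{-\gamma}\bigr).$$
\end{proposition}

\begin{proof}
\emph{The first bound.}
Fix $g_1,\dots,g_t$, $t\geq1$, so that the words in $F_t$ satisfy Lemma~\ref{words}(iii). Let $P=P_t(0)$ and $W\in\cW_t$. Let $\nu$ be the number of singular values of $PWP$ greater than $e^{-\Lambda^3}$. Put
$$M=p_{\ell_0}(A_t)/p_{\ell_0}(z_t),\qquad M'=WMW^{-1},\qquad\omega=e^{-\ve\ell_0}.$$
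Then $M\geq-\omega$, and $M\geq1$ on the range of $P$. The coefficients of $M$ have $\ell^2$-norm at most $\omega$ and $\ell^1$-norm at most $k^{\ell_0}$.

For $0\leq s\leq\omega^{-1/2}$ put $B_s=sM(1+sM)^{-1}+sM'(1+sM')^{-1}$. As in the Ihara--Bass formula,
$$(1+sM)(1-B_s)(1+sM')=1-s^2MM'.$$
We have $B_0=0$, while $B_s\geq P+WPW^{-1}-4\sqrt\omega$ at $s=\omega^{-1/2}$. The operator $P+WPW^{-1}$ has $\nu$ eigenvalues greater than $1+e^{-\Lambda^3}>1+4\sqrt\omega$. So at least $\nu$ eigenvalues of $B_s$ pass through $1$. Thus $MM'$ has at least $\nu$ eigenvalues in $[\omega,\infty)$, and $\nu\omega^{2j}\leq\|(MM')^j\|_2^2$ for every $j$.

The words $x_1Wy_1W^{-1}\cdots x_jWy_jW^{-1}$ occurring in $(MM')^j$ are reduced and distinct. If $w\neq w'$ are two of them and $8j\leq n/1000$, then the reduced form of $w^{-1}w'$ satisfies Lemma~\ref{words}(iv). Averaging over $g_{t+1}$ gives
$$\E\,\nu/D\leq\omega^{-2j}\bigl(\omega^{4j}+k^{4\ell_0j}q^{-cn}\bigr).$$
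Take $j=\lfloor c'n\log q/(\ell_0\Lambda)\rfloor$ with $c'$ small. Then $1\leq j\leq n/8000$, and $\E\,\nu\leq2q^{-cn/\Lambda}D$.

So, after decreasing $c$ and taking $T=P$, the index $t$ is $(0,q^{-cn/\Lambda}D)$-regular except with conditional probability $C_kq^{-cn/\Lambda}$. The probability of more than $k^{1/3}$ exceptions is at most $q^{-10n}$. Lemma~\ref{step} and a union bound over $V$ give the first bound.

\emph{The second bound.}
It follows from the first if $\log D\leq n_0n\log q$. Otherwise $n\geq n_0$. Put $\beta=m/n$, so that $e^{-2\Lambda^{10}}\leq\beta\leq1/k$, and let
$$j=\Bigl\lfloor\frac{\beta^2\log D}{n\log q}\Bigr\rfloor,\qquad\ell\approx\frac{jm\log q}{10\Lambda}.$$
Then $2\leq j\leq m/2$ and $k^\ell\leq q^{jm/20}\leq D^{\beta^3}$.

Let $F$ act on $E^j$. For $y\in E^j$, let $\psi(y,x)$ be the $m\times j$ matrix of the components of $y$ in $U_x$. This map satisfies the identity in Proposition~\ref{test}. Call $y$ \emph{good} if all $\psi(y,x)$ have rank at least $j/2$. These matrices then have $\Gamma$-orbits of size at least $q^{jm/4}$. The proportion of tuples that are not good is at most $|X|q^{-jm/4}$.

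Suppose that the ball of radius $\ell$ about $y$ consists of good tuples. Proposition~\ref{test} applies to this ball, so every entry in row $y$ of $A_t^\ell$ is at most $z_t^\ell$. Sum the entries at the scalar multiples of $y$, and average over all $y$. We get
$$\sum_{\supp(w)<n/2}A_t^\ell(w)\,q^{-j\supp(w)}\leq qz_t^\ell+k^{2\ell+1}|X|q^{-jm/4}\leq2qz_t^\ell.$$
So the words of support at most $m/\Lambda^2$ have total weight at most $e^{C\ell/\Lambda}z_t^\ell$. By \eqref{LT}, the other words have character ratio at most $D^{-c\beta/\Lambda^2}\leq k^{-\ell}$ on $V$. Now \eqref{moment} gives $N_V(\ve)\leq e^{-c\ell}D\leq D^{1-\gamma}$.
\end{proof}

\subsection*{Spreading}

We must show that the prescribed part of the generators does not trap the large eigenvectors.

\begin{lemma}\label{angle}
Suppose that $wE_1\cap E_1=0$. Then every $H$-bi-invariant function $\phi\geq0$ on $G$ satisfies $\E_{wHw^{-1}}\phi\leq C(\E_G\phi^2)^{1/2}$.
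\end{lemma}

\begin{proof}
Let $y$ be a basis of $E_1$ and $e=\dim E_1$. By (G1), the double coset $HxH$ is determined by the \emph{type} of $(y,xy)$. This consists of the matrix of inner products between $y$ and $xy$, and the space of linear relations among these $2e$ vectors. Let $b$ be the number of possible matrices. There are at most $q^{2ej}$ relation spaces of dimension $j$. By (G3), for uniform $x\in G$, a type that occurs and has $j$ relations has probability between $cq^{-nj}/b$ and $Cq^{-(n-2e)j}/b$.

Now take $x$ uniform in $wHw^{-1}$, the classical group of $(wE_1)^\perp$. The projection $y'$ of $y$ to that space is linearly independent. The inner products of $(y,xy)$ determine those of $(y',xy')$, and every relation of the first pair is a relation of the second. Apply the upper estimate to $y'$, in dimension at least $n-e$. A given type of $(y,xy)$ with $j$ relations then has probability at most
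$$C\sum_{i\geq j}q^{2ei}q^{-(n-3e)i}/b\leq Cq^{-(n-5e)j}/b.$$
So the second distribution of types has density at most $Cq^{5ej}$ with respect to the first. The second moment of this density is at most $C\sum_jq^{-(n-14e)j}\leq C$. Apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{clspread}
Suppose that $wE_1\cap E_1=0$ for all non-open words of length at most $R$. Let $V$ be irreducible, $a\geq\ve$, and $\delta$ small in terms of $k$. If $P=P_t(a)$ has rank at most $\delta^{10}D$, then it is $\delta$-spread.
\end{lemma}

\begin{proof}
The case $H=G$ was noted in \S\ref{sec:rep}. In the other case, let $\Pi$ be the spectral projection of $\cE(P)$ for the eigenvalues greater than $\delta$. Its rank $\rho$ satisfies $\rho\leq\delta^{-1}\rk P\leq\delta^9D$. The function $\phi(x)=\tr(\Pi x\Pi x^{-1})$ is $H$-bi-invariant, takes values in $[0,\rho]$, and has mean $\rho^2/D$ on $G$.

Let $w$ be non-open, with $|w|\leq R$. Since $w\Pi w^{-1}$ commutes with $wHw^{-1}$, Cauchy--Schwarz and Lemma~\ref{angle} give
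$$\|\Pi w\Pi\|_2^2=\phi(w)\leq\bigl(\rho\,\E_{wHw^{-1}}\phi\bigr)^{1/2}\leq C\rho(\rho/D)^{1/4}\leq C\delta^{5/4}\rk P.$$
Now $\Pi P\Pi\leq z_t(\ve)^{-R}\,\Pi A_t^R\Pi$. By \eqref{open}, the open words contribute at most $k^{-5}$ in norm. The other words contribute an operator with at most $C_k\delta^{5/4}\rk P\leq\delta\rk P$ eigenvalues greater than $k^{-5}$. Since $2k^{-5}\leq k^{-4}$, the lemma follows.
\end{proof}

We can now finish the classical case. The hypothesis on $E_1$ in Lemma~\ref{clspread} holds whp by Lemma~\ref{words}(i). By Proposition~\ref{cldens}, whp each non-trivial irreducible $V$ satisfies $N_V(a)\leq\delta^{10}D$, with
$$a=\ve,\qquad\delta^{10}=\min\bigl(q^{-n/\Lambda^2},D^{-\gamma}\bigr).$$
Lemma~\ref{clspread} and Proposition~\ref{machine} allow us to replace $(a,\delta)$ by $(a+k^{-1/10},\delta^2)$. The probability of failure is at most $C_k\delta^J\leq q^{-10n}$. After $2\Lambda^{12}$ rounds we have $\delta^{10}D<1$ and $a\leq2\ve$. There are at most $q^{2n}$ representations, so whp $N_V(2\ve)=0$ for all of them.

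\section{The alternating groups}\label{sec:alt}

We work in $G=\Sym(\Omega)$, $|\Omega|=n$, and obtain the symmetric groups at the same time.

\begin{theorem}\label{sym}
For $k=2d$ large in terms of $\ve$, and $n$ large in terms of $k$, both $\Alt(n)$ and $\Sym(n)$ have $k$-regular Cayley graphs with $\lambda\leq(2+9\ve)\sqrt k$.
\end{theorem}

The analogue of Lemma~\ref{angle} fails here. We shall instead prove that projections are spread by counting the fixed points of long words.

\subsection*{The generators}

Attach trees at the missing edges of $X$ to get a Schreier graph of $F$. Let $\tilde X$ be the part of it within distance $R$ of $X$. Put $r=|\tilde X|+1$ and $m=\lfloor e^{-\Lambda^3}n/r\rfloor$, so that $r$ and $n/m$ are at most $e^{\Lambda^{13}}$. Choose disjoint \emph{blocks} $B_x\subset\Omega$, $x\in\tilde X$, each identified with $\{1,\dots,m\}$. Let $\Omega_1$ be their union and $\Omega_0=\Omega\setminus\Omega_1$. The union of the blocks with $x\in X$ is the \emph{core}.

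Take $\Gamma=\Alt(m)$. Let $g_i$ be uniform among the permutations which map $B_x$ onto $B_{s_ix}$ for each $s_i$-edge of $\tilde X$, and which do so by $\gamma(s_i,x)$ when the edge belongs to $X$. Then (A1) holds with
$$H=\Sym(\Omega_0)\times\prod_{x\in\tilde X\setminus X}\Sym(B_x).$$
In the Schreier graph on $\Omega$, the edges lying over $X$ are called \emph{core edges}.

We shall twice use the following remark. Let $Y$ and $B$ be subsets of a finite $F$-set, and let $B^+$ be the set of points at distance less than $R$ from $B$. Then
\begin{equation}\label{cut}
(1-1/R)\|A_t\|_Y\leq\max\bigl(\|A_t\|_{B^+},\|A_t\|_{Y\setminus B}\bigr).
\end{equation}
Indeed, let $f\geq0$ be supported on $Y$. For some $1\leq i\leq R$, the edges between distances $i-1$ and $i$ from $B$ carry at most a fraction $1/R$ of $\la A_tf,f\ra$. Deleting them gives \eqref{cut}.

\begin{lemma}\label{points}
Whp the following hold.

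{\rm(i)} Every non-trivial word of length at most $\Lambda^2$ has at most $\sqrt n$ fixed points.

{\rm(ii)} $\|A_t\|_Y\leq z_t(2\ve)$ for all $t$ and all $Y\subset\Omega$ with $|Y|\leq e^{-\Lambda^2}n$.
\end{lemma}

\begin{proof}
(i) By the girth of $X$, every cycle of length at most $\Lambda^2$ contains a non-core edge. Reveal the trajectory of a point. For it to close up, some newly revealed edge must land in a set of at most $C_k$ points. So the expected number of fixed points is at most $C_k$.

(ii) Condition on the non-core edges lying over $\tilde X$. They form a forest. The edges of $g_i$ not lying over $\tilde X$ form a uniform bijection between two sets of size at least $n/2$. At most $\binom nj(Ck)^s$ sets of size $s$ span exactly $j$ components of the forest. Such a set spans more than $j+\ve s$ of the remaining random edges with probability at most $(Ck)^{3s}(s/n)^{j+\ve s}$. The union bound is
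$$\sum_{1\leq s\leq e^{-\Lambda^2}n}\bigl((Ck)^4(s/n)^\ve\bigr)^s=o(1).$$
So whp every subset $Y'$ of such a $Y$ spans at most $(1+\ve)|Y'|$ non-core edges.

By max-flow min-cut, each non-core edge in $Y$ can be shared between its endpoints so that each vertex receives a total of at most $1+\ve$. For the share given to $x$, use
$$2f(x)f(y)\leq\theta f(x)^2+f(y)^2/\theta.$$
With $B$ the core, this gives $\|A_t\|_{Y\setminus B}\leq z_t+\ve\theta$. In $B^+$, give each non-core edge to its endpoint further from the core. The core edges have degree at most $\theta$, so $\|A_t\|_{B^+}\leq z_t$. Apply \eqref{cut}.
\end{proof}

We shall need the character bound of Larsen and Shalev~\cite{LaSh}. For $x\in\Sym(n)$ and $f=\max(1,\fix x)$, it states that
\begin{equation}\label{LaSh}
|\chi(x)|\leq\chi(1)^{1-\frac{\log(n/f)}{2\log n}+o(1)}.
\end{equation}

\begin{lemma}\label{rel}
Fix $0<\sigma\leq1/2$, and let $n$ be large. Let $\tau$ be an irreducible character of $H$, let $I$ be a set of direct factors of $H$, and let $M$ be the product of the degrees of $\tau$ on these factors. Suppose that $w\in G$ has at most
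$$n^{1-\sigma}+\frac{\log M}{8\log n}$$
fixed points in their supports. Then $\|\cE(w)\|_\tau\leq C_kM^{-c\sigma}$. Consequently the $g_i$ are admissible.
\end{lemma}

\begin{proof}
Colour the points moved by $w$ with three colours, so that $y$ and $wy$ always differ in colour. Let $K_i$ be the product of the symmetric groups on the intersections of colour class $i$ with the supports of the factors in $I$. Lemma~\ref{swap}(i) applies, with $\zeta(K)\leq C_k$.

Put $f=\log M/(8\log n)$. A uniform $x\in K$ fixes at least $j$ of the points permuted by $K$ with probability at most $(3r)^j/j!$. So, outside an event of probability $M^{-1/24}$, it has at most $2n^{1-\sigma}+2f$ fixed points in the supports.

If $f\leq n^{1-\sigma}$, apply \eqref{LaSh} to each factor. Otherwise, restrict the factors in $I$ to the pointwise stabilizer of these fixed points. All constituents have degree at least $Mn^{-4f}=M^{1/2}$, and we apply \eqref{LaSh} to permutations without fixed points. In both cases $|\tau(x)|/\tau(1)\leq C_kM^{-c\sigma}$, which proves the bound.

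Condition (A2) now follows from Lemma~\ref{points}(i). For (A3), let $v=ug_{t+1}$. The images of the core under $v$ and $v^{-1}$ are unions of blocks. The word $(us_{t+1})^2$ is reduced and shorter than $R$, so its path cannot leave the core and return. Hence no block outside the core lies in both images.

By Lemma~\ref{swap}(ii) we may replace $v$ by $v^{-1}$. So we may assume that the factors whose supports miss $v^{-1}(\mathrm{core})$ have $M\geq\tau(1)^{1/2}$. On these supports, $v^{-1}hv$ has no more fixed points than $h$ has outside the core. For uniform $h\in H$ this number is at most $\sqrt n+f$, outside an event of probability $M^{-1/24}$. Lemma~\ref{swap}(ii) now gives (A3).
\end{proof}

\subsection*{Components of small degree}

From now on we work on the events of Lemma~\ref{points}. For an irreducible $V$ with $D>1$, let $\Pi$ be the projection onto the $H$-isotypic components of irreducible degree at most $D^{1/\Lambda^{14}}$.

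The \emph{level} of a partition $\lambda$ of $n$ is $\kappa=n-\max(\lambda_1,\lambda_1')$. We have
\begin{equation}\label{level}
\log\dim\lambda\geq c\,\kappa\log(en/\kappa).
\end{equation}
Indeed, $\dim\lambda\geq\binom{n-\kappa}{\kappa}$ if $\kappa\leq n/4$, and $\dim\lambda\geq e^{cn}$ otherwise (see~\cite[\S2]{LS1}).

\begin{lemma}\label{small}
$\|\Pi P_t(3\ve)\|\leq k^{-2}$.
\end{lemma}

\begin{proof}
Let $V$ have partition $\lambda$ and level $\kappa$, and put $b=\kappa\log(en/\kappa)$.

\emph{Case 1: $\log D\geq100\,b\log r$.}
Let $\bigotimes\tau_i$ be a constituent of the restriction of $V$ to a Young subgroup with $j$ factors. We claim that
\begin{equation}\label{young}
D\leq\binom n\kappa j^{2\kappa}\prod_i\dim\tau_i .
\end{equation}
After transposing, $\lambda_1=n-\kappa$. Let $\bar\tau_i$ be $\tau_i$ without its first row. By Pieri's rule, $\lambda$ is obtained by adding $j$ horizontal strips to a constituent $\nu$ of the induction product of the $\bar\tau_i$. Since $\lambda_1$ is at most the sum of the first rows of the $\tau_i$, we have $|\nu|\leq\kappa$. Thus $\dim\nu\leq j^\kappa\prod\dim\tau_i$. The part of $\lambda$ below row $j$ fits inside $\nu$. Counting standard tableaux gives $D\leq\binom n\kappa j^\kappa\dim\nu$, and \eqref{young} follows.

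Let $w$ be non-open, with $|w|\leq R$. It moves the core off itself. Partition $\Omega$ into the core and the supports of the factors of $H$, and refine this partition by its image under $w$. The resulting Young subgroup has at most $r^2$ factors. It has the form $K'\times K''$, with $K'\leq H$ and $K''\leq wHw^{-1}$.

If $\Pi w\Pi\neq0$, then $V$ has a constituent for this subgroup of degree at most $D^{2/\Lambda^{14}}$. This contradicts \eqref{young}. So $\Pi w\Pi=0$, and \eqref{open} gives $\|\Pi P_t(3\ve)\|^2\leq k^{-5}$.

\emph{Case 2: $\log D<100\,b\log r$.}
Every $\Sym(\Omega_0)$-constituent of the range of $\Pi$ has degree at most $e^{100b/\Lambda}$. By \eqref{level}, its level is at most $\kappa/10$. Hence $\Pi\leq\Pi^++\Pi^-$, where $\Pi^+$ (respectively $\Pi^-$) projects onto the $\Sym(\Omega_0)$-components with at most $\kappa/10$ boxes outside the first row (respectively column).

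By the content formula, the sum of $1-(xy)$ over all transpositions acts on $V$ by a scalar $L$ with $n(n-\lambda_1)/2\leq L\leq n(n-\lambda_1)$. Let $L_0$ be the same sum for $\Sym(\Omega_0)$. It is at most $n\kappa/10\leq L/5$ on the range of $\Pi^+$. So $\Pi^+\leq2(L-L_0)/L$.

For $\xi\in V$ define a function on $\Omega$ by
$$f_\xi(x)=\Bigl(\frac1{4L}\sum_{y\neq x}\|\xi-(xy)\xi\|^2\Bigr)^{1/2}.$$
The map $\xi\mapsto f_\xi$ is equivariant, subadditive and norm preserving, and $\|\Pi^+\xi\|\leq2\|f_\xi1_{\Omega_1}\|$.

Let $\ell=\Lambda^2$. A unit vector $\xi$ in the range of $P_t(3\ve)$ equals $A_t^\ell\xi'$ with $\|\xi'\|\leq z_t(3\ve)^{-\ell}$, and then $f_\xi\leq A_t^\ell f_{\xi'}$. Lemma~\ref{points}(ii) applies to the $\ell$-neighbourhood of $\Omega_1$. Therefore
$$\|\Pi^+\xi\|\leq2\bigl(z_t(2\ve)/z_t(3\ve)\bigr)^\ell\leq k^{-3}.$$
For $\Pi^-$, use $1+(xy)$ in place of $1-(xy)$.
\end{proof}

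By Lemma~\ref{small} and \eqref{moment}, for $a\geq3\ve$ and even $\ell$, all the projections $P_t(b)$ with $b\geq a$ are $\delta$-spread as soon as
\begin{equation}\label{crit}
z_t(a)^{-\ell}\sum_wA_t^\ell(w)\,\|(1-\Pi)\cE(w)\|\leq\delta .
\end{equation}

\subsection*{From tuples to all representations}

Let $\Omega^{(j)}$ be the set of $j$-tuples of distinct points, and put $K=k^{1/40}$.

\begin{lemma}\label{low}
Whp $N_V(4\ve)=0$ for all irreducible $V$ with $1<D\leq n^K$.
\end{lemma}

\begin{proof}
By \eqref{level}, $V$ or its twist by the sign character occurs in $\ell^2(\Omega^{(j)})$ for some $j\leq C_k$. On this space the kernel of $\cE(w)$ is doubly stochastic and constant on the $H$-orbits of pairs of tuples. Call two tuples \emph{linked} if they share an entry outside the core. The linked pairs contribute at most $C_k(1+\fix w)/n$ to each row sum and column sum.

On the other pairs, $\cE(w)$ agrees with a kernel that depends only on the two separate $H$-orbits. This second kernel annihilates the orthogonal complement of the $H$-invariant vectors. The linked pairs contribute at most $C_k/n$ to its row and column sums. By Schur's test,
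$$\|(1-\Pi)\cE(w)\|\leq C_k(1+\fix w)/n\qquad\text{on }V.$$

Take $\ell\approx\log n/\Lambda$. Applying Lemma~\ref{points}(ii) to balls of radius $\ell$, we get
\begin{equation}\label{one}
\sum_wA_t^\ell(w)\fix(w)/n\leq z_t(2\ve)^\ell .
\end{equation}
So \eqref{crit} holds with $a=3\ve$ and $\delta=n^{-c/\Lambda}$. Since $cJ/\Lambda>2K$, Proposition~\ref{machine} gives the result for each of these boundedly many $V$.
\end{proof}

For $j_*\leq n/2$, let $\mathcal D(a,\gamma,j_*)$ be the event that
$$N_{\ell^2(\Omega^{(j)})}(a)\leq n^{-\gamma j}|\Omega^{(j)}|\qquad\text{for all }1\leq j\leq j_*.$$

\begin{proposition}\label{loop}
Let $4\ve\leq a\leq7\ve$, and suppose that $\mathcal D(a,e^{-\Lambda^{15}},j_*)$ holds whp. Then whp $N_V(a+\ve)=0$ for all irreducible $V$ with $1<D\leq n^{2j_*}$.
\end{proposition}

\begin{proof}
Assume $\mathcal D(a,\gamma,j_*)$ for some fixed $0<\gamma\leq1/3$ and $4\ve\leq a\leq8\ve$. Let $n^K<D\leq n^{2j_*}$, and put
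$$j=\Bigl\lfloor\frac{\eta\log D}{\Lambda^{16}\log n}\Bigr\rfloor,\qquad
\ell\approx\frac{\gamma j\log n}\Lambda,\qquad\sigma=\frac{\gamma\eta}{20\Lambda}.$$
Then $1\leq j\leq j_*$ and $k^\ell\leq n^{\gamma j}$. So the normalized trace of $A_t^\ell$ on $\Omega^{(j)}$ is at most $2z_t(a)^\ell$.

A word with more than $j+n^{1-\sigma}$ fixed points fixes a proportion at least $n^{-\sigma j}\geq e^{-\eta\ell/10}$ of $\Omega^{(j)}$. These words therefore have total weight at most $2e^{\eta\ell/10}z_t(a)^\ell$. For the other words, Lemma~\ref{rel} gives
$$\|(1-\Pi)\cE(w)\|\leq C_kD^{-c\sigma/\Lambda^{14}}\leq k^{-\ell}.$$
Hence the left side of \eqref{crit}, at $a+\eta$, is at most $e^{-\eta\ell/10}\leq D^{-\gamma/K}$. Since $J=K^2$, Proposition~\ref{machine} gives
\begin{equation}\label{gain}
N_V(a+2\eta)\leq C_kD^{1-\gamma K}
\end{equation}
outside an event of probability $C_kD^{-\gamma K}$. By \eqref{zeta} and Lemma~\ref{low}, whp \eqref{gain} holds for all $V$ with $1<D\leq n^{2j_*}$.

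Now let $j\leq j_*$ be arbitrary. A constituent of $\ell^2(\Omega^{(j)})$ has multiplicity at most its degree. So the constituents of degree at most $n^{j/10}$ have total dimension at most $\zeta(G)n^{2j/5}\leq n^{-j/2}|\Omega^{(j)}|$. Applying \eqref{gain} to the others, we obtain
$$\mathcal D\bigl(a+2\eta,\ \min(\gamma K/20,1/3),\ j_*\bigr).$$
After at most $\Lambda^{15}$ rounds we reach $\gamma=1/3$, and then the right side of \eqref{gain} is less than $1$. The total increase of $a$ is at most $2\eta(\Lambda^{15}+1)\leq\ve$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sym}]
Put $\gamma=e^{-\Lambda^{15}}$, $j_0=\lceil e^{\Lambda^{14}}\rceil$ and $\beta=m/n$. The normalized trace of $A_t^\ell$ on $\Omega^{(j)}$ is at most its normalized trace on $\Omega$. So \eqref{one} gives $\mathcal D(4\ve,\gamma,j_0)$. By Proposition~\ref{loop}, whp each $A_t$ has norm at most $z_t(5\ve)$ on the functions of sum zero on $\Omega^{(j_0)}$.

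Let $j_0\leq j\leq n/2$. Let $B\subset\Omega^{(j)}$ consist of the tuples with fewer than $\beta j/2$ entries in some block of the core. Let $Y\subset\Omega^{(j)}$ have size at most $n^{\beta j/4}$. We bound both terms on the right of \eqref{cut}.

Let $\psi(y,x)$ record which entries of $y$ lie in $B_x$, and their positions there. This map satisfies the identity in Proposition~\ref{test}. For $y\notin B$ its values have $\Gamma$-orbits of size at least $\frac12(m/e)^{\beta j/2}\geq2|X||Y|$. Thus $\|A_t\|_{Y\setminus B}\leq z_t$.

Next, let $f\geq0$ be a unit vector supported on $B^+$. Draw a tuple with law $f^2$, and select $j_0$ of its coordinates at random. Let $\bar f^{\,2}$ be the law of the resulting tuple, with $\bar f\geq0$. By Cauchy--Schwarz, $\la A_tf,f\ra\leq\la A_t\bar f,\bar f\ra$.

Let $B_0\subset\Omega^{(j_0)}$ consist of the tuples with fewer than $3\beta j_0/4$ entries in some block of the core. By Hoeffding's inequality for sampling without replacement, $\bar f^{\,2}$ has mass at most $e^{-c\beta^2j_0}$ outside $B_0^+$. By the same inequality, $B_0^+$ has density at most $k^{R+1}|X|e^{-c\beta^2j_0}$. Both numbers are less than $k^{-2}$. So the projection of $\bar f$ onto the constants has norm at most $2/k$, and $\|A_t\|_{B^+}\leq z_t(5\ve)+1$.

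By \eqref{cut}, $\|A_t\|_Y\leq z_t(6\ve)$. Apply this to the balls of radius $\ell\approx\beta j\log n/(4\Lambda)$. Every diagonal entry of $A_t^\ell$ on $\Omega^{(j)}$ is then at most $z_t(6\ve)^\ell$, and \eqref{moment} gives $\mathcal D(7\ve,\gamma,\lfloor n/2\rfloor)$. By Proposition~\ref{loop}, whp $N_V(8\ve)=0$ for every irreducible $V$ with $D>1$.

Finally, the signs of the $g_i$ are independent and uniform. As $d$ is fixed, the conclusion still holds whp after conditioning on these signs. Taking all the $g_i$ even gives the theorem for $\Alt(n)$. Taking exactly $\lfloor d/2\rfloor$ of them odd gives it for $\Sym(n)$.
\end{proof}

Together with \S\ref{sec:small} and \S\ref{sec:cl}, this proves Theorem~\ref{main}.

\end{document}
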